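\documentclass[aps,prd,notitlepage]{revtex4-2}

\usepackage{amsmath,amssymb}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Proof of nonaxisymmetric instability of rapidly rotating
black holes\\ in six and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that rapidly rotating Myers-Perry black holes with a single spin
are linearly unstable against nonaxisymmetric gravitational perturbations
in every dimension $D\ge6$. Growing modes of azimuthal number $m\ne0$
exist whenever $a/r_h\ge C_D|m|^{1/3}$, where $a$ is the spin parameter
and $r_h$ the horizon radius. The number of unstable modes is therefore at
least of order $(a/r_h)^3$. For any $\delta>0$ and all sufficiently large
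$D$, we also prove that the $m=2$ bar mode grows for every
$a\ge(1+\delta)r_h$, and we determine its limiting frequency.
\end{abstract}

\maketitle

\noindent
{\bf\em I Introduction}: A stationary black hole (BH) can be the outcome
of a collapse or a collision only if it survives small disturbances. In
four dimensions, the Kerr BH has no exponentially growing mode
\cite{Whiting}. Its higher-dimensional counterpart, the Myers-Perry BH
\cite{MP86}, behaves differently (see \cite{ER08} for a review). For
spacetime dimensionality $D\ge6$, a BH rotating in one plane may have an
arbitrarily large ratio of the spin parameter $a$ to the horizon radius
$r_h$, and its horizon then flattens into a thin disk.

Emparan and Myers \cite{EM03} argued that such a disk inherits the
Gregory-Laflamme instability of black branes \cite{GL93} (see
\cite{Coll} for a direct proof for the five-dimensional string). The
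resulting axisymmetric instability was found numerically in \cite{Dias}.
For axisymmetric perturbations there is also a variational criterion, based
on the canonical energy \cite{HW}. It does not extend to perturbations that
break the symmetry along the rotation, because superradiance spoils the
sign of the energy flux.

The nonaxisymmetric instability, also anticipated in \cite{EM03}, was first
studied in simulations by Shibata and Yoshino. They reported a growing bar
mode for $D=5$ when $a/\mu^{1/2}\gtrsim0.87$, with $\mu$ the mass parameter
\cite{SY1}, and subsequently for $D=6$--$8$ \cite{SY2}. Later linear
\cite{DHS} and nonlinear \cite{BFKP} computations confirmed the instability
for $D=6,7$ but did not find it for $D=5$. The most accurate thresholds,
$a/r_h=0.90498$ for $D=6$ and $0.83228$ for $D=7$, were computed by Santos
\cite{Santos}, who separated the perturbation equations. A formal
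expansion in $1/D$ predicts that the mode of azimuthal number $m\ge2$ grows
for $a/r_h>\sqrt{m-1}$ \cite{ST,AEL}. All this evidence is either numerical,
for a few values of $D$ and $m$, or formal. We are not aware of a proof of
the nonaxisymmetric instability of these BHs in any dimension.

In this paper, we give such a proof for every $D\ge6$ and every $m\ne0$
(Theorem 1). At fixed $D$, the required spin is at most of order
$|m|^{1/3}$, which for large $m$ is much smaller than the large-$D$ formula
suggests. We also prove the predicted growth and frequency at large $D$,
uniformly in the spin (Theorem 2). Our starting point is the recent
construction by Lyu and Zhao \cite{LZ} of metric perturbations from a
scalar potential. The separation of variables is theirs; our contribution
is to show that the coupled radial and angular boundary value problems have
growing solutions. No numerical computation is used.

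\medskip\noindent
{\bf\em II Setting and Methodology}: With $n:=D-4\ge2$, the metric is
\beq
ds^2=-dt^2+\frac{\mu r^{1-n}}{\Sigma}(dt-a\sin^2\theta\,d\varphi)^2
+\frac{\Sigma}{\Delta}dr^2+\Sigma\,d\theta^2
+(r^2+a^2)\sin^2\theta\,d\varphi^2+r^2\cos^2\theta\,d\Omega_n^2,
\eeq
where $a>0$, $x:=a\cos\theta\in[0,a]$, $\Sigma:=r^2+x^2$, and
$\Delta:=r^2+a^2-\mu r^{1-n}$. By a {\it growing mode} we mean a solution
$h_{ab}\propto e^{-i\omega t+im\varphi}$ of the linearized vacuum Einstein
equation with $\im\omega>0$ that is smooth outside and on the future
horizon, decays exponentially as $r\to\infty$ at fixed $t$, and is not pure
gauge. By complex conjugation it suffices to take $m\ge1$. In the proofs we
set $r_h=1$, so that $\mu=1+a^2$, and write
\beq
\gamma:=-i\omega,\qquad \sigma:=\gamma+im/a,\qquad \ep:=a^{-2}.
\eeq

The BH carries the principal tensor
$J=-r\,dr\wedge(dt-a\sin^2\theta\,d\varphi)
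+x\,dx\wedge[dt-(r^2+a^2)d\varphi/a]$, which obeys
$\nabla_aJ_{bc}=g_{ab}\xi_c-g_{ac}\xi_b$ with $\xi=\pa_t$. The eigenvalues
of $J_a{}^b$ are $\pm r$, $\pm ix$, and $0$. Let $s_1,s_2$ be nonzero
constants with $s_1^2\ne s_2^2$, and put $A:=s_1+s_2$, $B:=s_1s_2$, and
$\tau:=1/(s_1-s_2)$. For a scalar $Z$, define
\beq
U^{(1)}:=(s_1+J)^{-1}(dZ-2\tau Z\xi),\qquad
U^{(2)}:=(s_2+J)^{-1}(dZ+2\tau Z\xi),
\eeq
together with $U:=U^{(1)}+U^{(2)}$ and $w:=\xi\cdot(U^{(1)}-U^{(2)})/A$.
The result that we take from \cite{LZ} is the following. If
\beq
\Box Z=2\xi\cdot U,\qquad
\nabla\cdot U^{(1)}=-\nabla\cdot U^{(2)}=\tau\,\xi\cdot U-w,
\label{LZeq}
\eeq
then, wherever the inverses exist, the symmetric part $h_{ab}$ of
\beq
[(s_2+J)^{-1}]_a{}^c\,
\bigl(\nabla_cU^{(1)}_b+\tau\xi_cU_b+w\,g_{cb}\bigr)
\label{h}
\eeq
is a transverse traceless solution of the linearized Einstein equation.
These are Eqs.~(2)--(4) of \cite{LZ}, with polarization parameters
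$is_1,is_2$; we have used their symmetry of $h_{ab}$ under
$1\leftrightarrow2$.

We next write out the separation for a single spin. Let $u$ stand for
either $r$ or $ix$, and set
\beq
F:=\begin{cases}1+\ep r^2-(1+\ep)r^{1-n}&(u=r),\\
E:=1-\ep x^2&(u=ix),\end{cases}
\qquad G:=\sigma+\ep\gamma u^2,\qquad K_{1,2}:=G\pm2\tau F .
\eeq
The null vectors $N_\pm=\pa_u\pm[(1+\ep u^2)\pa_t+a^{-1}\pa_\varphi]/F$
satisfy $\xi\cdot N_\pm=\mp1$ and $N_\pm^aJ_{ab}=\pm uN_{\pm b}$. Apart
from the sphere, the inverse metric is
$(a^2/\Sigma)[FN_+N_-]^{u=r}_{u=ix}$, and $\sqrt{|g|}\propto\Sigma(rx)^n$.
Take $Z=e^{\gamma t+im\varphi}R(r)S(x)$, and let $\Psi(u)$ denote either
$R$ or $S$. Then $U^{(j)}(N_\pm)=Z(\Psi'/\Psi\pm K_j/F)/(s_j\pm u)$. The
first of Eqs.~(\ref{LZeq}) holds if both factors obey, with the same
constant $\Lambda$,
\beq
\frac{\chi}{u^n}\Bigl(\frac{u^nF}{\chi}\Psi'\Bigr)'
=\Bigl(\Lambda+\frac{G^2}{F}-V\Bigr)\Psi,
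\label{ode}
\eeq
where $\chi:=(u^2-s_1^2)(u^2-s_2^2)=(u^2+B)^2-A^2u^2$ and
\beq
V:=\sum_{j=1,2}\frac{2s_jK_j}{u^2-s_j^2}
=\frac{4(u^2+B)F+2A(u^2-B)G}{\chi}.
\eeq
Eliminating $\Psi''$ by Eq.~(\ref{ode}), we find
\beq
\nabla\cdot U^{(1)}-\tau\xi\cdot U+w
=\frac{a^2Z}{\Sigma}\Bigl[\frac{\Pi(u)}{u^2-s_1^2}\Bigr]^{u=r}_{u=ix},
\qquad
\Pi:=uK_1'+(n-1)K_1+2\tau\Bigl(s_1+\frac{2B}{A}\Bigr)G-s_1\Lambda .
\eeq
The mass term drops out of $\Pi$, which is thus the same even quadratic
polynomial for both coordinates. Hence the remaining equations in
(\ref{LZeq}) follow from $\Pi(s_1)=0$ and its image under
$1\leftrightarrow2$. Separating the parts odd and even in $s_1-s_2$, we
write these two conditions as
\begin{gather}
LA=2(\sigma-\ep\gamma B),\qquad
4(n+1)(L+\ep)B+8\ep\gamma AB=(n-1)(LA^2-4),\nonumber\\
\Lambda=nL+(n+3)\ep\gamma A+2(n+1)\ep,
\label{pol}
\end{gather}
where the last equation defines $L$.

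The singularity of the radial equation at $r=-s_1$ is only apparent.
Indeed, that equation is equivalent to
\beq
FR'=(r+s_1)Y-K_1R,\qquad
Y'=\Bigl(\frac{K_1}{F}-\frac nr+\frac1{r-s_1}+\frac{2r}{r^2-s_2^2}\Bigr)Y
+\frac{M}{r+s_1}R,
\label{sys}
\eeq
where
\beq
M:=\Lambda+K_1'+\frac{nK_1}{r}-4\tau(G+\tau F)-\frac{2K_1}{r-s_1}
-\frac{2(rK_1+s_2K_2)}{r^2-s_2^2},
\eeq
and $M(-s_1)=-\Pi(s_1)/s_1=0$. The exponents at the horizon are
$\pm\kappa$, with $\kappa:=G(1)/F'(1)$.

\smallskip\noindent
{\bf Lemma 1.} {\it Assume Eqs.~(\ref{pol}), $\re\gamma>0$,
$|\kappa|<1/2$, $s_1^2\ne s_2^2$, $\re s_j\ne0$, and
$s_1,\pm s_2\notin[1,\infty)$. Let $(R,Y)\ne0$ be an exponentially decaying
solution of Eqs.~(\ref{sys}) that equals $(r-1)^\kappa$ times an analytic
pair near $r=1$. Let $S\ne0$ be an angular solution that equals $E^{m/2}$
times an analytic function of $x^2\in[0,a^2]$. Then $h_{ab}$ is a growing
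mode.}

\smallskip\noindent
{\it Proof.} The function $\exp(\gamma t+im\varphi+\int G\,dr/F)$ is smooth
in ingoing coordinates, so $Z$ is smooth on the future horizon. It is also
smooth at $\theta=0$ and $\pi/2$. The tensor $(s_2+J)^{-1}$ is smooth for
$r\ge1$, and the only eigenvalue of $s_1+J$ that can vanish is the simple
one, $s_1+r$. The corresponding eigenvector $FN_+$ is smooth and nonzero up
to the horizon, and $U^{(1)}(FN_+)=e^{\gamma t+im\varphi}YS$ is smooth.
Therefore $h_{ab}$ is smooth. It decays exponentially because $R$ does.

To exclude pure gauge we use the Weyl component of Eq.~(14) of \cite{LZ},
which for a single spin is obtained as follows. Let $N_1,N_2$ be $N_+$ for
$u=r,ix$, and $d:=r-ix$. The equation for $\nabla J$ gives
$\nabla_{N_j}N_j=0$ and $\nabla_{N_1}N_2=\nabla_{N_2}N_1=(N_2-N_1)/d$.
Consequently, with $h_{jk}:=h(N_j,N_k)$,
\beq
I:=2(N_1N_2+2/d^2)h_{12}-N_1(N_1-2/d)h_{22}-N_2(N_2+2/d)h_{11}
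\eeq
vanishes for every pure gauge perturbation. Let $v_j$ be
$(u+s_1)(u+s_2)$ for the two coordinates, and
$T_j:=(v_jN_j^2-v_j'N_j+2)/v_j^2$. Equation (\ref{h}) gives $h_{jj}=T_jZ$
and
\beq
2v_1v_2h_{12}=\bigl[(v_1+v_2-d^2)N_1N_2+2(v_2/d-d)N_1-2(v_1/d-d)N_2+4\bigr]Z,
\eeq
whence $I=-d^2T_1T_2Z$. If $I\equiv0$, one factor $\Psi$ is annihilated by
its $T_j$, and so by $N_j^3=v_j^{-1}N_jv_j^2T_j$. It is then a polynomial
times $\exp(-\int G\,du/F)$. For $R$ this requires $2\kappa$ to be an
integer, whereas $0<|2\kappa|<1$. For $S$ it means
$S=e^{-i\gamma x}[(a+x)/(a-x)]^{m/2}\times$polynomial. Since $S$ is even,
$e^{2i\gamma x}$ would be rational, which is false. \hfill$\square$

\smallskip
We use standard facts on singular points of ordinary differential
equations, including the holomorphic dependence of Frobenius and decaying
solutions on parameters \cite{Olver}, and three elementary tools. The first
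is Green's identity along a line in the complex plane \cite{Hille}: if
$(P\psi_s)_s=W\psi$ with $s$ real, then
\beq
\bigl[P\psi_s\bar\psi\bigr]=\int\bigl(P|\psi_s|^2+W|\psi|^2\bigr)ds .
\label{green}
\eeq
The second is compactness. Suppose that a sequence of equations converges
locally uniformly, and normalize the Cauchy data of a chosen solution to
unit length. Suppose also that, along every convergent sequence of
parameters, each limit of these solutions is proportional to one specified
solution of the limiting equation. Then, after normalization by a fixed
linear functional, the solutions converge locally uniformly in the
parameters. The third tool is a form of the WKB approximation.

\smallskip\noindent
{\bf Lemma 2.} {\it Let $\psi''+O(1)\psi'=X^2[Q+o(1)]\psi$ as $X\to\infty$,
with holomorphic coefficients, on a domain in which neither $Q$ nor $\psi$
vanishes. Then $(\psi'/X\psi)^2\to Q$ locally uniformly.}

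\smallskip\noindent
{\it Proof.} Let $z_X\to z$, and normalize the Cauchy data of
$\psi(z_X+\zeta/X)$ at $\zeta=0$. Any limit is a nonzero function
$c_+e^{\sqrt{Q(z)}\zeta}+c_-e^{-\sqrt{Q(z)}\zeta}$. By Hurwitz's theorem it
has no zero in the $\zeta$ plane, and so $c_+c_-=0$. The same argument
gives uniformity in parameters. \hfill$\square$

\medskip\noindent
{\bf\em III Results}: The first theorem holds in each fixed dimension.

\smallskip\noindent
{\bf Theorem 1.} {\it For every $D\ge6$ there are constants $X_0,c>0$ with
the following property. If $m\ne0$ is an integer and
\beq
X:=\bigl[(r_h/a)^2+|m|(r_h/a)^3\bigr]^{-1/2}\ge X_0,
\eeq
then the BH has at least $cX$ growing modes of azimuthal number $m$, with
distinct frequencies and $\im\omega\ge c/r_h$.}

\smallskip
In particular, the hypothesis holds for $a/r_h\ge C_D|m|^{1/3}$ with a
suitable $C_D$. Summing over $m$, we see that the number of
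nonaxisymmetric growing modes is at least of order $(a/r_h)^3$ at large
spin. The second theorem gives an explicit range of spins when $D$ is
large.

\smallskip\noindent
{\bf Theorem 2.} {\it For every integer $m\ge2$ and every $\delta>0$ there
is $D_0$ such that, for all $D\ge D_0$ and all
$a\ge(\sqrt{m-1}+\delta)r_h$, the BH has a growing mode of azimuthal number
$m$ with}
\beq
\bigl|(a+ir_h)\,\omega-(m-1)-i\sqrt{m-1}\,\bigr|<\delta .
\label{freq}
\eeq

\smallskip\noindent
{\it Proof of Theorem 1.} Put $\eta:=m/a^3$, $p:=\ep X^2$, and
$q:=\eta X^2=1-p$. If the theorem failed, there would be a sequence of pairs
$(a,m)$ with $X\to\infty$ whose $j$th member violates the conclusion for
$c=1/j$. It is therefore enough to find some $c>0$ that works eventually
along any given sequence with $X\to\infty$ and $p\to p_0\in[0,1]$.

Along such a sequence $\ep,\eta\to0$, and $\ep\gamma=\ep\sigma-i\eta\to0$
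for bounded $\sigma$. We regard $\sigma$ and $\Lambda\ne0$ as the unknowns.
By the implicit function theorem, Eqs.~(\ref{pol}) determine $L$, $A$, and
$B$ holomorphically, with limits
\beq
L=\frac\Lambda n,\qquad A=\frac{2n\sigma}{\Lambda},\qquad
B=\frac{\Lambda_-(n\sigma^2-\Lambda)}{\Lambda^2},\qquad
\Lambda_-:=\frac{n(n-1)}{n+1}.
\label{AB}
\eeq
At $\sigma=0$ the limiting $s_j$ are $\pm\sqrt b$, where
$b:=\Lambda_-/\Lambda$. We work near real $\Lambda>\Lambda_-$, so that all
zeros of $\chi$ have modulus less than $1$.

\smallskip
{\it Step 1: the limiting radial problem.} In the limit, $F=f:=1-r^{1-n}$
and $G=\sigma$; this is the black brane limit of \cite{EM03}. Let
$R_H=(r-1)^{\sigma/(n-1)}[1+O(r-1)]$ be the horizon solution. Let
$R_\infty$ be the solution asymptotic to $e^{-\sqrt{\Lambda+\sigma^2}\,r}$
times a power of $r$, and let ${\cal W}(\sigma,\Lambda)$ be their Wronskian
at $r=2$. It is holomorphic, and real for real arguments.

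For $\sigma=0$, the substitution $R=(r^2+b)y$ gives
\beq
\Bigl[\frac{r^nf(r^2+b)^2}{(r^2-b)^2}\,y'\Bigr]'
=\frac{r^n(r^2+b)}{(r^2-b)^2}\,(\Lambda r^2-\Lambda_+)\,y,\qquad
\Lambda_+:=\frac{(n+2)(n-1)}{n+1}.
\label{static}
\eeq
For $\Lambda\ge\Lambda_+$ the horizon solution $y$ increases, so $R_H>0$.
Now evaluate the quadratic form on the right of Eq.~(\ref{green}), for
Eq.~(\ref{static}), on a fixed function of bounded support that equals $1$
near $r=1$. As $\Lambda\downarrow\Lambda_-$ we have $b\uparrow1$, and the
form tends to $-\infty$ because $\Lambda_-<\Lambda_+$. A positive regular
solution would make the form nonnegative, by Jacobi's factorization. Hence
$R_H$ has a zero when $\Lambda$ is close to $\Lambda_-$.

Let $\Lambda_0\in(\Lambda_-,\Lambda_+]$ be the supremum of the open set of
$\Lambda$ for which $R_H$ has a zero. For $\Lambda\ge\Lambda_0$ we have
$R_H>0$, so the coefficient of the growing exponential in $R_H$ is
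nonnegative. Along some sequence $\Lambda\uparrow\Lambda_0$, $R_H$ has a
first zero, which tends to infinity. Beyond it, Eq.~(\ref{static}) makes
$y$ negative and decreasing, so the coefficient is negative. Thus
${\cal W}(0,\Lambda)$ has a zero of odd order at $\Lambda_0$.

By Eq.~(\ref{AB}), the limiting equation and $R_\infty$ are even in
$\sigma$. At $(0,\Lambda_0)$, therefore, $\pa_\sigma R_H$ is itself a
solution, and its Wronskian with $R_\infty$ is $\pa_\sigma{\cal W}$. This
is nonzero, because $\pa_\sigma R_H$ has a logarithm at the horizon and
$R_\infty\propto R_H$ does not. The zeros of ${\cal W}$ near
$(0,\Lambda_0)$ consequently form a graph $\sigma=\sigma_0(\Lambda)$. The
function $\sigma_0$ is real on the real axis and has a zero of odd order at
$\Lambda_0$.

\smallskip
{\it Step 2: the angular problem.} Put $z:=x^2/X^2$, so that $E=1-pz$ and
$G=\sigma E+iqz$. For $|z|$ bounded away from zero we have $V=O(X^{-2})$,
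and $\psi:=(z^{(n+1)/2}/\chi)^{1/2}S$ obeys
\beq
E(E\psi_z)_z=\frac{X^2}{4}\Bigl[Q+O\Bigl(\frac{|E|}{X^2|z|}\Bigr)\Bigr]\psi,
\qquad Q:=-\frac{\Lambda E+(\sigma E+iqz)^2}{z}.
\label{wkb}
\eeq
Let $S_0$ be the even solution with $S_0(0)=1$, and $S_1\sim E^{m/2}$ the
solution regular at the axis $z=1/p$. We shall derive a quantization
condition of contour-integral type (cf.\ \cite{Dunham}) for
$S_0\propto S_1$. Let ${\cal C}$ be the positively oriented boundary of the
half disk $|z|\le z_1$, $\re z\ge0$. Here $z_1$ is large and fixed, and
exceeds $1/p_0$ if $p_0>0$. We follow $S_0$ on the part $|z|\le z_0$ of
${\cal C}$, with $z_0$ small, and $S_1$ on the remainder ${\cal C}_1$. The
pair $(\sigma,\Lambda)$ ranges over a polydisk ${\cal P}$ about
$(0,\Lambda_0)$, which is chosen last and is independent of $X$.

Consider $S_0$ first, and let $k:=\sqrt{\Lambda_0}$. At the center of
${\cal P}$ and for $X=\infty$, the equation in $x$ is real. Hence
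$S_0\sim x^{2-n/2}(Ce^{-ikx}+\bar Ce^{ikx})$ with $C\ne0$. For large fixed
$x_0$, small ${\cal P}$, and large $X$, the function $v:=\pa_xS_0/S_0$
thus satisfies $|v+ik|<k/2$ on the arc $|x|=x_0$,
$\pi/8\le\arg x\le3\pi/8$. For $x_0\le|x|\le X\sqrt{2z_0}$, and as long as
this bound holds, $\pa_xv+v^2+k^2$ is as small as we please if $1/x_0$,
$z_0$, and ${\cal P}$ are small. Where $|v+ik|=k/2$, the derivative of
$|v+ik|$ along an outward ray is then at most
$k^2[1/4-\sin(\pi/8)]$ plus a small error, and so is negative. The bound
therefore persists, and $S_0$ has no zero in this sector. The same holds in
the conjugate sector, with $k\to-k$. Lemma 2 now gives
\beq
\frac{\pa_zS}{XS}\to-\frac{\sqrt Q}{2E}
\label{logder}
\eeq
for $S=S_0$ on ${\cal C}$ with $0<|z|\le z_0$. Here and below, limits are
evaluated at $p=p_0$ and the root is the principal one. The bound on $v$
fixes the sign, and also shows that the left side is $O(|z|^{-1/2})$ for
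$|x|\ge x_0$.

For $S_1$, join $1/p$ by a straight segment to a point $z_e$ near
${\cal C}_1$ with $\im z_e\ge0$; the lower half plane is treated in the
same way. These segments stay away from $z=0$, and $|E|\le|E(z_e)|$ is
bounded on them. At the center of ${\cal P}$, $Q$ equals
$Q_0:=q^2z-\Lambda_0E/z$. There are $\vartheta,c_1>0$, independent of $X$
and $z_e$, such that on the segments
\beq
0\le\arg Q_0\le\pi-\vartheta,\qquad |Q_0|\ge c_1\bigl(q^2|z|+|E/z|\bigr).
\label{sector}
\eeq
For $p_0>0$, this holds because both $z$ and $-E/z=p(z-1/p)/z$ lie in such
a convex sector: their arguments are nonnegative and at most $\arg z_e$ and
$\arg(z_e-1/p)$, respectively. For $p_0=0$, the segments become horizontal
and $q\to1$. Then $Q_0/z$ is close to $1$ where $|z|\ge z_1/2$, while on
the rest $\im Q_0=(q^2+\Lambda_0/|z|^2)\im z$ is bounded away from zero.

Since $2q|E|\le|E|^{1/2}(q^2|z|+|E/z|)$, Eq.~(\ref{sector}) shows that the
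bracket in Eq.~(\ref{wkb}) differs from $Q_0$ by an arbitrarily small
relative error, for small ${\cal P}$ and large $X$. Its product with
$e^{i\phi}$, where $\phi:=-(\pi-\vartheta)/2$, thus has positive real part.
We apply Eq.~(\ref{green}) in the real variable
$s=\log[E/E(z_e)]\in(-\infty,0]$, for which $E\pa_z=-p\pa_s$. Because
$\psi\sim e^{ms/2}$, there is no contribution from $s=-\infty$, and
$\re(e^{i\phi}\psi_s\bar\psi)>0$ at $z_e$. Hence $S_1$ has no zero near
${\cal C}_1$. Lemma 2 applies, and the last inequality selects the sign, so
that Eq.~(\ref{logder}) holds for $S=S_1$ on ${\cal C}_1$.

Integrating the logarithmic derivatives along ${\cal C}$, we obtain
holomorphic functions on ${\cal P}$ that converge uniformly:
\beq
\Theta_X:=\frac1{2iX}\log\frac{S_0(-iz_0)S_1(iz_0)}{S_0(iz_0)S_1(-iz_0)}
\ \longrightarrow\
\Theta:=-\frac1{2i}\oint_{\cal C}\frac{\sqrt Q}{2E}\,dz .
\eeq
The part $|x|\le x_0$ contributes only $O(1/X)$. In this formula $S_1$ is
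continued along ${\cal C}_1$, which for $p_0>0$ passes around the axis and
produces a factor $(-1)^m$. Put $m'=m$ if $p_0>0$ and $m'=0$ otherwise, and
suppose that
\beq
X\Theta_X\in\pi(\mathbb Z+m'/2).
\label{quant}
\eeq
Then some combination $S_1-C'S_0$, continued from the interval $(0,1/p)$,
vanishes at both points $\pm iz_0$. In the $x$ plane these points are
joined by a vertical segment, on which the normal form of the equation is
$d^2\psi/d(\im x)^2=W\psi$ with $W$ close to $\Lambda_0>0$. By
Eq.~(\ref{green}) the combination vanishes identically. Thus
Eq.~(\ref{quant}) implies that $S_0$ is regular at both ends.

The limit $\Theta$ is real when $\Lambda$ is real and $\sigma$ is
imaginary, since $Q$ then has real coefficients. Hence $\pa_\sigma\Theta$
is imaginary at $(0,\Lambda_0)$. At that point, the only cut of $\sqrt Q$
inside ${\cal C}$ runs from $0$ to the positive zero $z_t$ of $Q_0$.
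Collapsing the contour onto it gives
\beq
\pa_\Lambda\Theta=\frac1{2i}\oint_{\cal C}\frac{dz}{4z\sqrt{Q_0}}
=\int_0^{z_t}\frac{dz}{4z\sqrt{-Q_0}}>0 .
\eeq

\smallskip
{\it Step 3: a growing solution of the limiting conditions.} The function
$\Phi(\Lambda):=\Theta(\sigma_0(\Lambda),\Lambda)$ is real at $\Lambda_0$,
and Step 2 shows that $\re\Phi'(\Lambda_0)>0$. The set $\im\Phi=0$ is
therefore a smooth curve through $\Lambda_0$, with tangent
$1/\Phi'(\Lambda_0)$. Along it, $\re\sigma_0$ changes sign. This is
immediate if $\sigma_0'(\Lambda_0)\ne0$. Otherwise the tangent is real, and
it follows from the odd order of the zero of $\sigma_0$. We choose
$\Lambda_1$ on this curve, as close to $\Lambda_0$ as needed, such that
$\sigma_1:=\sigma_0(\Lambda_1)$ has positive real part and $\Phi'$ and
$\sigma_0'$ are nonzero there. If $p_0=1$, then $Q$ has real coefficients
for real $\sigma$ as well, so the curve is the real axis and $\sigma_1>0$.

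\smallskip
{\it Step 4: the radial problem at finite $X$.} We claim that, near
$(\sigma_1,\Lambda_1)$, the decaying radial solution converges to
$R_\infty$ after normalization. This needs proof because the equation does
not converge uniformly at infinity. With $\rho:=(r^n/\chi)^{1/2}$ and
$\psi:=\rho R$, it reads
\beq
(F\psi')'=W\psi,\qquad W=\Lambda+\frac{G^2}{F}-V+\frac{(F\rho')'}{\rho}.
\label{liou}
\eeq
Let $F_0:=1+\ep r^2$. For $|r|\ge r_0\gg1$ and $0\le\arg r\le\pi/4$, we have
$F=F_0[1+O(1/|r|)]$ and $G=\sigma F_0-i\eta r^2$, and the last two terms of
$W$ are $O(r_0^{-2}+X^{-2})$.

If $p_0=1$, then $\eta/\ep\to0$, and $G/F$ is close to $\sigma_1>0$ for
real $r\ge r_0$. Thus $\re W>0$, and Eq.~(\ref{green}) gives, for the
decaying solution,
\beq
\re(F\psi'\bar\psi)\le0\qquad(|r|\ge r_0).
\label{mono}
\eeq
If $p_0<1$, then $\eta/\ep=m/a$ is bounded below, and we take $|\sigma_1|$
much smaller than this bound and than $1$. Then $\re\gamma>0>\im\gamma$, so
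the solution behaving as $e^{-\gamma r}$ also decays on the ray
$\arg r=\pi/4$. On that ray, with $s=|r|$, we have $P=-iF$,
$F_0=1+i\ep s^2$, and $G=\sigma F_0+\eta s^2$. The three numbers $-iF_0$,
$\Lambda_0$, and $\eta^2s^4/F_0$ lie in the closed fourth quadrant.
Moreover, both $|F_0|$ and $\eta s^2$ are $O(1+\eta^2s^4/|F_0|)$, so $W$
differs from $\Lambda_0+\eta^2s^4/F_0$ by a small relative error.
Multiplying Eq.~(\ref{green}) by $e^{i\pi/4}$ and taking the real part, we
obtain Eq.~(\ref{mono}) on the ray.

In both cases Eq.~(\ref{mono}) passes to any limit of normalized
solutions. A solution of the limiting equation that is not proportional to
$R_\infty$ has $\psi'/\psi\to\sqrt{\Lambda+\sigma^2}$ and violates it. This
proves the claim.

The horizon solution converges as well. By Rouch\'e's theorem, the two
radial boundary conditions are met on a graph $\sigma=\sigma_X(\Lambda)$
over a small fixed disk about $\Lambda_1$, with $\sigma_X\to\sigma_0$.
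Hence $\Theta_X(\sigma_X(\Lambda),\Lambda)\to\Phi(\Lambda)$, and for large
$X$ this function takes every value in a fixed real interval about
$\Phi(\Lambda_1)$. At least $cX$ of these values satisfy
Eq.~(\ref{quant}). They give distinct frequencies because $\sigma_X$ is
injective near $\Lambda_1$, and $\re\gamma=\re\sigma\ge\re\sigma_1/2$.
Finally, $\kappa$ is small, the $s_j$ are close to $\pm\sqrt b$ with
$0<b<1$, and $A\ne0$ by Eq.~(\ref{AB}). Lemma 1 completes the proof.
\hfill$\square$

\medskip\noindent
{\it Proof of Theorem 2.} Put $\nu:=\sqrt{m-1}$ and $\alpha:=1/a$. As
before, it suffices to treat a sequence along which $n\to\infty$ and
$\alpha$ converges. Its limit, again called $\alpha$ in limiting formulas,
lies in $[0,1/\nu)$. Write
\beq
s_1=-1+\beta/n,\qquad s_2=a\hat s,\qquad \gamma=\alpha\hat\gamma,\qquad
L=\ep\ell,\qquad \Lambda=n\ep\lambda,
\eeq
and take $\beta$ (small) and $\hat s$ (with $\re\hat s>0$) as the unknowns.
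With $\hat A:=\hat s+\alpha s_1$ and $\hat B:=\alpha s_1\hat s$, the first
two of Eqs.~(\ref{pol}) become
\beq
\ell\hat A=2\hat\gamma(1-\hat B)+2im,\qquad
4(n+1)(\ell+1)\hat B+8\hat\gamma\hat A\hat B=(n-1)(\ell\hat A^2-4).
\eeq
They are linear in $\ell$ and $\hat\gamma$. Together with the third, they
define holomorphic functions of $(\beta,\hat s)$ with limits
\beq
\ell=\frac{4(1-\alpha\hat s)}{(\hat s+\alpha)^2},\qquad
\hat\gamma=\frac{\ell(\hat s-\alpha)/2-im}{1+\alpha\hat s},\qquad
\lambda=\ell+\hat\gamma(\hat s-\alpha)+2 .
\eeq
Substitution shows that $\lambda=m$ at
\beq
\hat s=\hat s_*:=\alpha+\frac{2(1-\nu\alpha)}{\nu+i},\qquad\text{where}\qquad
\ell=\frac{(\nu+i)^2-im\alpha}{1+i\alpha},\qquad
\hat\gamma=\frac{\nu(1-i\nu)}{1+i\alpha}.
\label{root}
\eeq
This root is isolated, since $\im\lambda\ne0$ for real $\hat s>\alpha$. It
satisfies $\re\hat s_*>0>\im\hat s_*$ and
$\re\hat\gamma=\nu(1-\nu\alpha)/(1+\alpha^2)>0$. We work in a small
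neighborhood of $(0,\hat s_*)$. There $\tau=O(\alpha)$, and for real
$r,x\ge0$ the quantities $|r\pm s_2|$, $|x^2+s_1^2|$, and $|x^2+s_2^2|$ are
comparable to $r+a$, $x^2+1$, and $x^2+a^2$. All estimates below are
consequently uniform in $a$.

{\it Radial condition.} Put $\zeta:=n(r-1)$ and $Y=n^2\hat Y$. For bounded
complex $\zeta$ we have $M=O(n)$. Since $M(-s_1)=0$, the maximum principle
gives $M/(r+s_1)=O(n^2)$. The system (\ref{sys}) therefore converges to
\beq
(1+\alpha^2)(1-e^{-\zeta})R_\zeta=(\zeta+\beta)\hat Y,\qquad
\hat Y_\zeta=-\hat Y .
\label{near}
\eeq
At finite $n$, the horizon solution is
$(R,\hat Y)=\zeta^\kappa[(\beta,2G(1)/n)+O(\zeta)]$ with $\kappa=O(1/n)$.
It is nonzero because $\re G(1)>0$, and it converges to the constant
solution $(\beta,0)$ of Eqs.~(\ref{near}).

For the decaying solution we use Eq.~(\ref{liou}) on the real range
$\zeta\ge\zeta_0$. Let $o(1)$ denote a quantity that is uniformly small
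when $\zeta_0$ and then $n$ are large. On this range $F=F_0[1+o(1)]$, and
both $F'/F$ and $1/|r+s_1|$ are $o(1)n/r$. It follows that
$(F\rho')'/(F\rho)=[1+o(1)]n^2/4r^2$. Also $K_j=O(\alpha F)$, so that
$\Lambda/F$ and $V/F$ are $O(n/r^2)$, while $|G/F_0-\gamma|\le m/2r$. Hence
\beq
\frac WF=\frac{n^2}{4r^2}+\gamma^2
+o(1)\Bigl(\frac{n^2}{r^2}+|\gamma|^2\Bigr).
\eeq
With $\phi:=-\arg\gamma$, both $e^{i\phi}F$ and $e^{i\phi}W$ have positive
real part, and Eq.~(\ref{green}) gives
$\re(e^{i\phi}\psi_\zeta\bar\psi)\le0$ for $\zeta\ge\zeta_0$. In the limit,
$\psi\propto e^{\zeta/2}(\zeta+\beta)^{-1/2}R$. For every solution of
Eqs.~(\ref{near}), $R$ tends to a constant, and the inequality forces this
constant to vanish. The limit of the decaying solution is thus the one with
$\hat Y=e^{-\zeta}$ and $R\to0$. The determinant of the horizon and
decaying solutions accordingly converges to $\beta$ times a nonvanishing
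factor.

{\it Angular condition.} With $y:=\cos\theta$ and $E=1-y^2$, the equation
is
\beq
\frac{\chi}{y^n}\Bigl(\frac{y^nE}{\chi}S_y\Bigr)_y
+\Bigl[n\lambda+\frac{(\hat\gamma E+im)^2}{E}-a^2V\Bigr]S=0 .
\eeq
Here $a^2V$ and $\chi_y/\chi$ are $O(1/y)$, and $(\chi_y/\chi)_y=O(1/y^2)$.
In the variable $\zeta:=nE/2$ the equation converges to
\beq
\zeta S_{\zeta\zeta}+(1-\zeta)S_\zeta
+\Bigl(\frac\lambda2-\frac{m^2}{4\zeta}\Bigr)S=0 .
\eeq
This is Kummer's equation for $\zeta^{-m/2}S$, with parameters
$(m-\lambda)/2$ and $m+1$, and the solution regular at the axis converges
to the regular Kummer solution.

For $\zeta\ge\zeta_0$, the function $\psi:=(y^n/\chi)^{1/2}S$ obeys
$(E\psi_y)_y=[1+o(1)](n^2E/4y^2)\psi$. For the solution regular at $y=0$,
Eq.~(\ref{green}) shows that $|\psi|$ increases with $y$ on this range. In
any limit, $e^{-\zeta/2}|S|$ is therefore nonincreasing for
$\zeta\ge\zeta_0$. This excludes growth as $e^\zeta$ and selects Tricomi's
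solution. The Wronskian of the two regular solutions thus converges to
$1/\Gamma((m-\lambda)/2)$ times a nonvanishing factor \cite{Olver}.

The radial determinant and the angular Wronskian are holomorphic in
$(\beta,\hat s)$, and their limits have the isolated common zero
$(0,\hat s_*)$. An isolated zero of a holomorphic map from $\mathbb C^2$ to
$\mathbb C^2$ has positive degree, and so persists under uniformly small
perturbations. For large $n$ there are therefore common zeros tending to
$(0,\hat s_*)$. At these, $s_1\to-1$, $s_2$ is neither real nor imaginary,
$\re\gamma>0$, and $\kappa\to0$, so Lemma 1 applies. Equation (\ref{root})
gives $(a+i)\omega\to\nu(\nu+i)$, which proves Eq.~(\ref{freq}).
\hfill$\square$

\medskip\noindent
{\bf\em IV Summary}: We have proved that singly spinning BHs have
nonaxisymmetric growing modes at large spin in every dimension $D\ge6$.
Every azimuthal number from $1$ up to a constant times $(a/r_h)^3$ is
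unstable, with a growth rate bounded below by a constant times $1/r_h$. For
large $D$, the bar mode grows for every spin above $(1+\delta)r_h$, and its
frequency approaches $(1+i)/(a+ir_h)$, the value predicted by the formal
expansion of \cite{ST,AEL}.

The cubic law has a simple interpretation, which was not used in the proof.
At the rim of the disk, where $x\sim r_h$, the transverse sphere has a
radius of order $r_h^2/a$, while the horizon has a circumference of order
$a^2/r_h$. The rim can thus accommodate of order $(a/r_h)^3$
Gregory-Laflamme wavelengths. This suggests that simulations at high spin
need an azimuthal resolution growing at the same rate.

Several questions remain open. The constants $C_D$ and $D_0$ come from
compactness arguments and are not explicit, so we do not recover the
numerical thresholds for $D=6,7$, and we have not shown that the exponent
$1/3$ is optimal. The $m=2$ modes of Theorem 1 are of Gregory-Laflamme
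type, and we do not identify them with the fundamental bar mode seen in
simulations. Our results are linear and do not determine the end state.
Finally, they say nothing about $D=5$, where the limiting function
$f=1-r^{1-n}$ vanishes identically and where the later numerical work
\cite{DHS,BFKP,Santos} finds no instability.

\end{document}
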